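\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Affine restriction in dimensions up to six]{Affine restriction inequalities for smooth hypersurfaces in dimensions up to six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $L^2$ Fourier restriction inequality with affine surface measure for every compact smooth hypersurface in $\R^n$, $n\le 6$, in the range $p<\frac{2(n+1)}{n+3}$. The endpoint holds for every larger power of the curvature. No convexity or finite type hypothesis is made, and both statements are optimal in this generality.
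\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is $L^2$ Fourier restriction to an arbitrary compact smooth hypersurface $\Sigma\subset\R^n$, possibly with boundary. If $\kappa$ is the Gaussian curvature and $d\sigma$ the surface measure, we set
$$
d\sigma_\gamma:=|\kappa|^\gamma\,d\sigma .
$$
The choice $\gamma=\frac1{n+1}$ gives the affine surface measure, which is preserved by affine maps of determinant one. When $\kappa$ has no zeros, the Stein--Tomas theorem \cite{Stein,Tomas} gives restriction from $L^p(\R^n)$ to $L^2(\Sigma)$ for $p\le p_n:=\frac{2(n+1)}{n+3}$. The $L^2$ affine restriction problem asks whether affine surface measure restores this range when $\kappa$ is allowed to vanish.

For general smooth hypersurfaces, the problem was solved by Sj\"olin \cite{Sj} when $n=2$ and by Li \cite{Li} when $n=3$; see also \cite{CKZ} for homogeneous polynomial surfaces. Lee and Oh \cite{LO} treated convex analytic hypersurfaces of finite type for $n\le5$, reaching the endpoint when $n\le4$. Two obstacles stand in the way of a general result for $n\ge4$. The damped Fourier decay estimate on which the classical proof would rest is false in general \cite{CDMM}. Moreover, $\ell^2$ decoupling into flat boxes, which Guth, Maldague and Oh \cite{GMO} proved for all surfaces in $\R^3$, fails by a power for hyperbolic paraboloids in higher dimensions, as they also showed. The $\ell^p$ decoupling theorems of \cite{BD3,LY1,LY2} lose a power when applied to $L^2$ data. Our main contribution is a substitute for $\ell^2$ decoupling in which the pieces are chosen according to the distribution of the $L^2$ mass of the function.

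To state the results, let $\mathcal R(p,\gamma)$ be the assertion that $\|\hat g\|_{L^2(d\sigma_\gamma)}\le C\|g\|_{L^p(\R^n)}$ for all Schwartz functions $g$.

\begin{theorem}\label{T:main}
Let $2\le n\le6$ and let $\Sigma\subset\R^n$ be a compact smooth hypersurface. Then $\mathcal R(p,\frac1{n+1})$ holds for all $1\le p<p_n$, and $\mathcal R(p_n,\gamma)$ holds for all $\gamma>\frac1{n+1}$.
\end{theorem}

We deduce this from the fact that Knapp examples govern the $L^2\to L^q$ problem for all semialgebraic sets. Put $q_n:=p_n'=\frac{2(n+1)}{n-1}$. Given $q>2$ and a bounded Borel set $N$, define
$$
S(N):=\sup\{\|f\|_q:\ \|f\|_2\le1,\ \hat f=0\text{ off }N\},\qquad \alpha:=\tfrac12-\tfrac1q,
$$
and let $v(N)$ be the supremum of the volumes of the convex subsets of $N$. Testing on bump functions gives $S(N)\gtrsim v(N)^\alpha$.

\begin{theorem}\label{T:knapp}
Let $2\le n\le 6$ and $2<q\le q_n$. If $N\subset[-1,1]^n$ is semialgebraic of complexity at most $D$, then for all $\eps>0$ and $0<\delta<1$,
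$$
S(N)\le C_{D,\eps,q}\,\big(\delta^{-\eps}v(N)^\alpha+\delta\big).
$$
\end{theorem}

None of the conditions on $p$ and $\gamma$ in Theorem \ref{T:main} can be relaxed.

\begin{proposition}\label{P:neg}
If $\kappa\not\equiv0$ and $p>p_n$, then $\mathcal R(p,\gamma)$ fails. If $0\le\gamma<\frac1{n+1}$, then $\mathcal R(p,\gamma)$ fails for some smooth $\Sigma$ and some $p<p_n$. Finally, $\mathcal R(p_n,\frac1{n+1})$ fails for some smooth $\Sigma$.
\end{proposition}

Thus the problem for smooth hypersurfaces is settled in dimensions $4$, $5$ and $6$. We do not settle it for $n\ge7$. The dimension enters only through Lemma \ref{L:lines}, which describes the lines on a variety of dimension at most four. We also do not decide whether $\mathcal R(p_n,\frac1{n+1})$ holds for all analytic $\Sigma$.

\subsection*{Overview}
Section \ref{S:neg} contains the examples behind Proposition \ref{P:neg}, and Section \ref{S:lines} the geometric input. In Section \ref{S:var} we show that if an arbitrary set $N$ lies near a variety of codimension two, then $S(N)$ is almost attained on a thin slab. The argument uses the broad--narrow method of Bourgain and Guth \cite{BG} and the iteration of Bourgain and Demeter \cite{BD1,BD2}. These give nothing along the rulings of cylinders contained in the variety, which we control by an incidence estimate in Section \ref{S:incidence}. In Section \ref{S:sheets} we pass to a slab for neighborhoods of smooth graphs, by a $TT^*$ argument that is insensitive to the signs of the curvatures. Iterating the two reductions gives Theorem \ref{T:knapp} in Section \ref{S:knapp}. Theorem \ref{T:main} follows in Section \ref{S:sum}.

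\subsection*{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on dimensions, exponents, $\eps$, complexity bounds, and geometric objects that have been fixed. The $\delta$-neighborhood of a set $E$ is $E_\delta$, and $H$ always denotes an affine hyperplane. The spectrum of a function is the support of its Fourier transform, and $\varphi(D)$ is the multiplier operator with symbol $\varphi$. We will often use that $S$ is monotone and that
$$
S(N\cup N')^2\le S(N)^2+S(N')^2,\qquad S(N)\lesssim|N|^\alpha,\qquad S(LN)=|\det L|^\alpha S(N)
$$
for invertible affine maps $L$.

\section{Sharpness: Proof of Proposition \ref{P:neg}}\label{S:neg}

The examples are variants of those of Knapp and Sj\"olin \cite{Sj}. Testing on a bump function shows that $\mathcal R(p,\gamma)$ implies
\begin{equation}\label{E:test}
\sigma_\gamma(P)\lesssim|P|^{2/p'}\quad\text{for every box }P.
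\end{equation}
A small cap at a point where $\kappa\ne0$ gives $p\le p_n$.

Now let $\Sigma$ be the graph of $\psi(y_1)+y_2^2+\dots+y_{n-1}^2$. If $|\psi|\le\delta$ on an interval $I$, take $P=I\times[-\delta^{1/2},\delta^{1/2}]^{n-2}\times[-n\delta,n\delta]$. Then \eqref{E:test} reads
$$
\delta^{\frac{n-2}2}\int_I|\psi''|^\gamma\lesssim\big(\delta^{\frac n2}|I|\big)^{2/p'}.
$$
For $\psi(s)=s^k$ and $I=[0,\delta^{1/k}]$, this forces $\gamma\ge\frac n{p'}-\frac{n-2}2-O(\frac1k)$. The right side tends to $\frac1{n+1}$ as $p\to p_n$ and $k\to\infty$.

Finally, let $\psi(s)=e^{-1/s}\sin(s^{-3})$ for $s>0$, and $\psi=0$ otherwise. With $I=[s-s^2,s]$, $\delta=e^{-1/s}$ and $(p,\gamma)=(p_n,\frac1{n+1})$, the ratio of the two sides is $\gtrsim s^{-4/(n+1)}$, which is unbounded as $s\to0$. \qed

\section{Lines on varieties of low dimension}\label{S:lines}

A semialgebraic set has complexity at most $D$ if it is described by at most $D$ polynomials of degree at most $D$. We use quantifier elimination and decomposition into Nash (semialgebraic and analytic) cells, both of which preserve bounded complexity \cite{BCR}. We need two further facts.
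\begin{itemize}
\item[(S1)] A Hausdorff limit of uniformly bounded compact semialgebraic sets of complexity at most $D$ and dimension at most $m$ is semialgebraic, of complexity $O_D(1)$ and dimension at most $m$ \cite{Br,vdD}.
\item[(S2)] A semialgebraic function of $a>0$ that tends to $0$ with $a$ is $O(a^c)$ for some $c>0$ \cite{BCR}.
\end{itemize}

Call a pair $(m,n)$ \emph{admissible} if $m\le3$ and $n>m$, or if $m=4$ and $n\ge6$. Let $M\subset\R^n$ be compact and semialgebraic of dimension $m\ge1$, with Zariski closure $\overline M$. A property holds at \emph{generic} points if it holds outside a closed semialgebraic subset of smaller dimension. A generic point of $M$ has a neighborhood $U\subset M$ that is a connected Nash manifold and is open in $\overline M$. For unit vectors $u$, put
$$
V_u:=\{\xi\in U:\ \xi+\R u\subset\overline M\},\qquad \mathcal I:=\{(\xi,u):\xi\in V_u\}.
$$
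The sets $V_u$ have bounded complexity. Given $\Gamma\subset\mathcal I$, write $V_u^\Gamma:=\{\xi:(\xi,u)\in\Gamma\}$.

\begin{lemma}\label{L:lines}
Let $(m,n)$ be admissible. A generic point of $M$ has a neighborhood $U$ for which one of the following holds.
\begin{itemize}
\item[(i)] $U\subset M'+Y$, where $Y\neq\{0\}$ is a subspace, $M'\subset Y^\perp$ is compact and semialgebraic, $\dim M'<m$, and $(\dim M',\dim Y^\perp)$ is admissible.
\item[(ii)] Every $V_u$ has dimension less than $m$, and $\mathcal I$ is a finite union of Nash manifolds $\Gamma$ on which $(\xi,u)\mapsto u$ has constant rank. Each $\Gamma$ has one of two types.
\begin{itemize}
\item[(A)] There is an analytic submersion $F:U\to\R^l$ that is locally constant on every $V_u^\Gamma$, and each fiber of $F$ lies in some $V_u$.
\item[(B)] For each $(\xi,u)\in\Gamma$, only finitely many $(\xi,u')\in\Gamma$ satisfy $u'\in T_\xi V_u^\Gamma$ or $u\in T_\xi V_{u'}^\Gamma$.
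\end{itemize}
\end{itemize}
\end{lemma}

The last case of the proof is a special case of a theorem of Segre \cite{Se}.

\begin{proof}
We work on one $m$-dimensional cell $U$ of $M$, and discard subsets of smaller dimension as needed. If $U$ lies in a hyperplane, or if a fixed nonzero vector is tangent to $U$ everywhere, then (i) holds. Assume that neither happens. By analyticity, $\dim V_u<m$ for all $u$.

We may decompose $\mathcal I$ into cells
$$
\Gamma=\{(\xi,u(\xi,s)):\ \xi\in U,\ s\in(0,1)^e\}
$$
on which the rank is constant. Here $e\le m-2$, since $U$ is not flat. We argue by descending induction on $e$, so subsets of $\Gamma$ of smaller dimension may be removed and treated later. Cells with $e=0$ have type (B).

\emph{The case $e=1$.} Let $E(\xi,s):=T_\xi V^\Gamma_{u(\xi,s)}$. Suppose first that $u(\xi,s')\notin E(\xi,s)$ for some $(\xi,s,s')$. By analyticity, the set of $(\xi,s)$ such that $u(\xi,s')\in E(\xi,s)$ for all $s'$ has smaller dimension than $\Gamma$. The same is true with $s$ and $s'$ exchanged. After removing these sets we have type (B), because a discrete semialgebraic set is finite.

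Otherwise $\Pi(\xi):=\operatorname{span}_s u(\xi,s)$ lies in every $E(\xi,s)$. If $E$ is independent of $s$, it is a distribution with an integral manifold through each point. The Frobenius theorem gives, locally, an analytic submersion whose fibers are its connected leaves. Each leaf has an open subset in some $V_u$, and hence lies in $V_u$. This is type (A).

If $E$ depends on $s$, then $2\le\dim\Pi<\dim E<m$ at generic $\xi$. Thus $m=4$, $\dim E=3$ and $\dim\Pi=2$. For generic $\xi$, the hypersurfaces $V^\Gamma_{u(\xi,s)}$ of $U$ have infinitely many tangent spaces at $\xi$, so their union has interior. For $\xi'$ in this union, $\Pi(\xi)\cap\Pi(\xi')\ne\{0\}$. By analyticity this holds for all $\xi,\xi'$. Planes that meet pairwise in lines either share a line, which we have excluded, or lie in a three-dimensional space $Y$. Projection along $Y$ has rank at most $2$ on $U$, and $\dim Y^\perp\ge3$. So (i) holds.

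\emph{The case $e=2$.} Here $m=4$ and $n\ge6$. Write $U$ locally as the graph of $(g_1,\dots,g_{n-4})$. We claim that at generic points the Hessians $D^2g_j$ are not all multiples of one form of rank at least two. If they were, then after relabeling $D^2g_j=c_jD^2g_1$ on an open set, with $D^2g_1$ of rank at least two. Symmetry of third derivatives gives $\partial_ic_j\,\partial_{kl}g_1=\partial_kc_j\,\partial_{il}g_1$, so $c_j$ is constant. Then $U$ lies in a hyperplane, a contradiction.

The Hessians vanish on the three-dimensional cone generated by the $u(\xi,s)$. By the claim, at generic $\xi$ this cone spans a hyperplane $W(\xi)$ of $T_\xi U$, and $W(\xi)$ is the only hyperplane on which they all vanish. Since $\xi+W(\xi)\subset\overline M$, uniqueness shows that $W$ is locally constant along $\xi+W(\xi)$. These flats therefore foliate $U$. The set $\{\xi:u\in W(\xi)\}$ contains $V_u^\Gamma$, is a union of leaves, and has dimension less than $4$. So it is a finite union of leaves, and $\Gamma$ has type (A).
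\end{proof}

\section{Bounds near varieties of low dimension}\label{S:var}

In this section and the next, $N$ is a bounded Borel subset of $\R^n\times\R^k$, $k\ge0$, with no further structure. Sets and multipliers on $\R^n$ are extended trivially in the last $k$ variables, which are needed only for the induction.

\begin{theorem}\label{T:slab}
Let $(m,n)$ be admissible, $2<q\le q_n$, and $q<\infty$. Let $M\subset[-1,1]^n$ be semialgebraic, of dimension at most $m$ and complexity at most $D$. Then for $0<\delta\le1$ and $N\subset M_\delta$,
$$
S(N)\lesssim_{D,\eps}\delta^{-\eps}\sup_HS(N\cap H_\delta).
$$
\end{theorem}

The case $m=0$ is trivial. We assume the theorem for all smaller values of $m$, with any $n$ and $k$.

\subsection{Reduction to a generic point}
For $A>0$, consider the hypothesis
\begin{equation}\label{E:hyp}
S(N)\le A,\qquad S(N\cap H_\rho)\le A\rho^\eps\quad\text{for all }H\text{ and all }\delta\le\rho\le1.
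\end{equation}
Call a compact set $E\subset\R^n$ \emph{removable} if for all $\eps,\eta\in(0,1)$ there is $\delta>0$ such that every $N\subset E_\delta$ obeying \eqref{E:hyp} has $S(N)\le\eta A$.

\begin{lemma}\label{L:compact}
It suffices to show that compact semialgebraic sets of dimension at most $m$ are removable.
\end{lemma}

\begin{proof}
Suppose that the ratio of the two sides in Theorem \ref{T:slab} tends to infinity along a sequence $(M_j,N_j,\delta_j)$, with $M_j$ closed. Among parallelepipeds $P\subset\R^n$ containing a ball of radius $\delta_j$, choose $P_j$ to maximize $|P|^{-\eps/n}S(N_j\cap P)$ up to a factor $2$. Then $S(N_j\cap P_j)\gtrsim\delta_j^\eps S(N_j)$. Let $w_j$ be the least width of $P_j$. Since $O(w_j/\delta_j)$ slabs of width $\delta_j$ cover $P_j$, we must have $w_j/\delta_j\to\infty$.

Let $L_j$ map $P_j$ affinely onto $[-1,1]^n$, and put $N_j':=L_j(N_j\cap P_j)$. This set lies within $O(\delta_j/w_j)$ of $L_jM_j\cap[-2,2]^n$. By (S1), a subsequence of the latter sets converges to a compact semialgebraic set of dimension at most $m$. The part of $H_\rho$ in $[-1,1]^n$ lies in a box of volume $O(\rho)$ containing a ball of radius $\rho$. So maximality gives
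$$
S(N'_j\cap H_\rho)\lesssim\rho^{\eps/n}S(N_j'),\qquad C\delta_j/w_j\le\rho\le1.
$$
Removability of the limit, with $A=CS(N_j')$, yields $S(N_j')\le\frac12S(N'_j)$ for large $j$. This is absurd.
\end{proof}

Let $M$ be compact and semialgebraic of dimension $m$. By the inductive hypothesis, sets of smaller dimension are removable, as are compact sets satisfying Lemma \ref{L:lines}(i). Given $\eta$, we may thus dispose of a small neighborhood of the nongeneric points, and cover the rest of $M$ by finitely many neighborhoods of generic points. It remains to prove that a compact semialgebraic set $M_0\subset U$ is removable when $U$ satisfies Lemma \ref{L:lines}(ii). Fix $U$, $M_0$ and $\eps$.

\subsection{Gauges}
Put $J:=\lceil4(n+2)/\eps\rceil$. To a small dyadic number $\rho$ we attach the scales
$$
\sigma_i:=\rho^{2^i},\qquad0\le i\le J.
$$
Let $R$ be $\{0\}$ or a line through the origin. Decompose $g=\sum_Pg_P$ by a smooth partition of unity in frequency, adapted to the sets $P=\tau+R$ with $\tau$ in a grid of $\sigma$-cubes in $R^\perp$. Define
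$$
D^R_\sigma(g):=\Big(\sum_P\|g_P\|_q^2\Big)^{1/2}.
$$

\begin{definition}
A \emph{gauge} assigns to each small dyadic $\rho$ and each probability measure $\mu$ on $\R^n$ a seminorm
$$
G_\rho(g)=\Big(\sum_\pi\|\varphi_\pi(D)g\|_q^q\Big)^{1/q},
$$
given by finitely many $\varphi_\pi\in C_c^\infty(\R^n)$, with the following properties.
\begin{itemize}
\item[(G1)] $\sum_\pi\int(1+|y|)|\check\varphi_\pi(y)|\,dy\le C_\rho$, uniformly in $\mu$.
\item[(G2)] Suppose that $N\subset(M_0)_\delta$ obeys \eqref{E:hyp} with $\delta\le\sigma_J$, that $\|f\|_2=1$, and that $\hat f=0$ off $N$. If $\mu$ is the projection of $|\hat f|^2$ to $\R^n$, then $G_\rho(f)\lesssim A$, uniformly in $\rho$.
\end{itemize}
\end{definition}

For $\Gamma$ of type (B), a \emph{chart} is a closed box $\cK\subset\Gamma$ in Nash coordinates given by the constant rank theorem for $(\xi,u)\mapsto u$. Fix countably many charts whose interiors cover these $\Gamma$. The next proposition is proved in Section \ref{S:incidence}. Its constants are independent of $\rho$, $\mu$ and $u$, and $g$ denotes a function in $L^q(\R^n)$ with spectrum in $(M_0)_1$.

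\begin{proposition}\label{P:gauge}
\leavevmode
\begin{itemize}
\item[(1)] There is a gauge such that $D^{\{0\}}_{\sigma_i}(g)\lesssim\sigma_i^{\eps}G_\rho(g)$ for $0\le i\le J$.
\item[(2)] For each $\Gamma$ of type (A) there is a gauge such that $\|g\|_q\lesssim\rho^{\eps/2}G_\rho(g)$ whenever the spectrum of $g$ lies within $\rho$ of a fiber of $F|_{M_0}$.
\item[(3)] For each chart $\cK$ there are a gauge and $c>0$ with the following property. If the spectrum of $g$ lies within $\sigma_J$ of $V_u^\cK$, then there is $h$, with spectrum contained in that of $g$, such that
$$
\|g-h\|_q\lesssim\rho^cG_\rho(g),\qquad D_{\sigma_i}^{\R u}(h)\lesssim\sigma_i^{\eps/2}G_\rho(g)\quad(0\le i\le J).
$$
\end{itemize}
\end{proposition}

Enumerate these gauges as $G^1,G^2,\dots$, normalized so that the constant in (G2) is $1$. Define
$$
\cG_\delta(g)^q:=\sum_{\ell,j}2^{-\ell}j^{-2}\,G^\ell_{2^{-j}}(g)^q,
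$$
where the sum runs over $\ell\le1/\delta$ and those permitted $\rho=2^{-j}$ for which $\sigma_J\ge\delta$. This seminorm increases as $\delta$ decreases. It satisfies (G1) with a constant $C_\delta$, and $\cG_\delta(f)\lesssim A$ for $f$ as in (G2). Also, $\rho^cG^\ell_\rho\lesssim_{\ell,c}\rho^{c/2}\cG_\delta$ once $\delta$ is small.

\subsection{A multilinear estimate}
The following is the iteration of Bourgain and Demeter \cite{BD1,BD2}. We recall the proof to show that no curvature is used.

\begin{lemma}\label{L:multi}
Let $n':=\dim R^\perp\ge2$, and let $V'$ be a compact subset of a smooth submanifold of $R^\perp$. Let $\nu_1,\dots,\nu_{n'}\in R^\perp$ be unit normals at points $\xi_j\in V'$, with $|\det(\nu_j)|\ge c_0$. Suppose that $g_j$ has spectrum in $(V'_{\sigma_J^2}\cap B(\xi_j,r))+R$, where $r$ is small in terms of $c_0$. Then
$$
\Big\|\prod_j|g_j|^{1/n'}\Big\|_q\lesssim_{c_0}\rho^{-n-1}\prod_{i=0}^J\prod_jD^R_{\sigma_i}(g_j)^{\gamma_i/n'},
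$$
where $\gamma_i=2^{-i-1}$ for $i<J$ and $\gamma_J=2^{-J}$.
\end{lemma}

\begin{proof}
By the inequalities of H\"older and Minkowski, we may freeze the physical variable along $R$. So assume $R=\{0\}$ and $n'=n$; note that $q_n\le q_{n-1}$. Let $w_L(x):=L^{-n}(1+|x|/L)^{-100n}$ and
$$
A_p(\sigma,L):=\Big\|\prod_j\Big(\sum_\tau(|g_{j,\tau}|^p*w_L)^{2/p}\Big)^{1/2n}\Big\|_q .
$$
Take $\frac1p=\frac14+\frac1{2q}$, so that $q\le q_n$ is equivalent to $\frac q{np}\le\frac1{n-1}$. We claim that for $\sigma=\sigma_i$ and any $\eps'>0$,
\begin{equation}\label{E:inflate}
A_p(\sigma,\sigma^{-1})\lesssim\sigma^{-\eps'}A_p(\sigma,\sigma^{-2}).
\end{equation}
The spectrum of $g_{j,\tau}$ has diameter $O(\sigma)$, and width $O(\sigma^2)$ in a direction close to $\nu_j$. Hence $|g_{j,\tau}|^p*w_{1/\sigma}$ has a majorant $F_\tau$ that is essentially constant on $\sigma^{-1}\times\sigma^{-2}$ tubes in that direction. Its average $\bar F_\tau$ over $CB$, for a ball $B$ of radius $\sigma^{-2}$, is $\lesssim\inf_B|g_{j,\tau}|^p*w_{1/\sigma^2}$. By H\"older's inequality,
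$$
\sum_\tau F_\tau^{2/p}\le\Phi_j^{2/p}\Big(\sum_\tau\bar F_\tau^{2/p}\Big)^{1-2/p},\qquad\Phi_j:=\sum_\tau\bar F_\tau^{2/p-1}F_\tau .
$$
The multilinear Kakeya inequality \cite{BCT} says that the average of $\prod_j\Phi_j^{1/(n-1)}$ over $B$ is $\lesssim\sigma^{-\eps'}\prod_j\bar\Phi_j^{1/(n-1)}$. The same then holds with the exponent $\frac q{np}$. Since $\bar\Phi_j=\sum_\tau\bar F_\tau^{2/p}$, summing over $B$ gives \eqref{E:inflate}.

Let $a_i:=A_2(\sigma_i,\sigma_i^{-1})$ and $D_i:=\prod_jD^R_{\sigma_i}(g_j)^{1/n}$. H\"older's inequality gives $A_2\lesssim A_p\le A_2^{1/2}A_q^{1/2}$, and Minkowski's gives $A_q(\sigma_i,L)\lesssim D_i$. Local $L^2$ orthogonality gives $A_2(\sigma_i,\sigma_i^{-2})\lesssim a_{i+1}$. Together with \eqref{E:inflate},
$$
a_i\lesssim\sigma_i^{-\eps'}a_{i+1}^{1/2}D_i^{1/2},\qquad a_J\lesssim D_J.
$$
The left side of the desired inequality is $\lesssim\rho^{-n}a_0$. Iterate, with $\eps'=1/J$.
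\end{proof}

\subsection{Proof of Theorem \ref{T:slab}}
Call a compact set $V\subset M_0$ \emph{good} if for each $\eta>0$ there is $\delta>0$ such that, for every $\mu$,
\begin{equation}\label{E:good}
\|g\|_q\le\eta\,\cG_\delta(g)\quad\text{for all }g\in L^q(\R^n)\text{ with spectrum in }V_\delta.
\end{equation}
If $M_0$ is good, then it is removable: raise \eqref{E:good} to the power $q$, integrate in the last $k$ variables, and use $\cG_\delta(f)\lesssim A$. We show by induction on $\dim V$ that every compact semialgebraic $V\subset M_0$ is good, starting from the empty set.

\emph{Step 1: Localization.} Suppose that $Z\subset V$ is good and that each point of $V\setminus Z$ has a good neighborhood in $V$. Then $V$ is good. Indeed, given $\eta$, let $\delta_0$ be a scale for which \eqref{E:good} holds for $Z$. Take a finite smooth partition of unity $1=\chi+\sum_l\chi_l$ near $V$, with $\chi$ supported in $Z_{\delta_0}$ and each $V\cap\operatorname{supp}\chi_l$ interior to a good neighborhood. By (G1),
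$$
\|\chi(D)g\|_q\le\eta\,\cG_{\delta_0}(g)+C_{\delta_0}\sum_l\|\chi_l(D)g\|_q .
$$
For any $\eta'>0$ and small $\delta$, we have $\|\chi_l(D)g\|_q\le\eta'\|\check\chi_l\|_1\cG_\delta(g)$. Choosing $\eta'$ last proves the assertion.

We may therefore assume that $V$ is a small compact neighborhood of a generic point in a connected Nash manifold $\widetilde V\subset M_0$.

\emph{Step 2: Rulings.} Let $R:=\bigcap_{\xi\in\widetilde V}T_\xi\widetilde V$, and suppose that $R\ne\{0\}$. Then $\widetilde V\subset V_u$ for every unit vector $u\in R$. Since the point is generic, we may assume that $V\times\Omega$ lies in a single $\Gamma$, for some nonempty open subset $\Omega$ of the unit sphere of $R$.

If $\Gamma$ has type (A), then $V$ lies in a fiber of $F$, and it is good by Proposition \ref{P:gauge}(2). If $\Gamma$ has type (B), then $\Omega$ is finite, because $\Omega\subset T_\xi V_u^\Gamma$ for $u\in\Omega$ and $\xi$ interior to $V$. Thus $R=\R u$, and we may assume that $V\subset V_u^\cK$ for a chart $\cK$.

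We are left with this case and the case $R=\{0\}$. In both, $V$ projects into a smooth submanifold of $R^\perp$. Given $\rho$, and $g$ with spectrum in $V_\delta$ for small enough $\delta$, Proposition \ref{P:gauge} provides $h$ with spectrum in $V_\delta$ such that
\begin{equation}\label{E:h}
\|g-h\|_q\lesssim\rho^cG_\rho(g),\qquad D^R_{\sigma_i}(h)\lesssim\sigma_i^{\eps/2}G_\rho(g).
\end{equation}
When $R=\{0\}$ we take $h=g$.

\emph{Step 3: Broad and narrow points.} For a unit vector $w\in R^\perp$, let
$$
V(w,s):=\{\xi\in V:\ \dist(w,T_\xi\widetilde V)\le s\}.
$$
By the definition of $R$ and analyticity, $\dim V(w,0)<\dim V$, so $V(w,0)$ is good. Fix $\eta$. By compactness of the sphere, there is one $\delta_1>0$ such that \eqref{E:good} holds at scale $\delta_1$ for all the sets $V(w,\delta_1)$. We will choose $K$ large, then $\rho$ small, then $\delta$ small.

Write $h=\sum_Qh_Q$, using frequency cubes $Q$ of side $1/K$, and pick $\xi_Q\in V$ within $O(1/K)$ of each relevant $Q$. Let $\psi$ be a Schwartz function with compact spectrum and $|\psi|\ge1$ on $[0,1]^n$. For $b\in\Z^n$ put $\psi_b:=\psi(\cdot/K-b)$. Call $Q$ \emph{significant} for $b$ if
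$$
\|\psi_bh_Q\|_q\ge K^{-n-1}\max_{Q'}\|\psi_bh_{Q'}\|_q,
$$
and let $e_b$ be the sum of $\psi_bh_Q$ over the other cubes. Since $\sum_Q\|h_Q\|_q^q\lesssim\|h\|_q^q$, we have $\sum_b\|e_b\|_q^q\lesssim K^{-q}\|h\|_q^q$.

Call $b$ \emph{narrow} if the points $\xi_Q$ of its significant cubes lie in a single $V(w,\delta_1)$. In that case
$$
\|\psi_bh-e_b\|_q\le\eta\,\cG_{\delta_1}(\psi_bh)+C_{\delta_1}\|e_b\|_q .
$$
The $\ell^q_b$ norm of $\psi_b(x-y)-\psi_b(x)$ is $O(|y|/K)$. So (G1) lets us commute $\psi_b$ with the multipliers in $\cG_{\delta_1}$, and
\begin{equation}\label{E:narrow}
\Big(\sum_{b\text{ narrow}}\|\psi_bh\|_q^q\Big)^{1/q}\lesssim\eta\,\cG_{\delta_1}(h)+C_{\delta_1}K^{-1}\|h\|_q .
\end{equation}

If $b$ is not narrow, we can successively choose significant cubes $Q_1,\dots,Q_{n'}$ and unit normals $\nu_j$ at $\xi_{Q_j}$, each at distance at least $\delta_1$ from the span of its predecessors. Then $|\det(\nu_j)|\ge\delta_1^{n}$ and $\|\psi_bh\|_q\lesssim K^C\prod_j\|\psi_bh_{Q_j}\|_q^{1/n'}$. Since $h_Q$ has spectrum of diameter $O(1/K)$,
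$$
\|\psi_bh_Q\|_q^{1/n'}\lesssim K^C\,|h_Q|^{1/n'}*w_K(x),\qquad|x-Kb|\le K.
$$
Apply Minkowski's inequality, and then Lemma \ref{L:multi} to translates of the $h_{Q_j}$. As $D^R_\sigma(h_Q)\lesssim D^R_\sigma(h)$, \eqref{E:h} gives
\begin{equation}\label{E:broad}
\Big(\sum_{b\text{ not narrow}}\|\psi_bh\|_q^q\Big)^{1/q}\le C_K\rho^{-n-1+\eps J/4}G_\rho(g)\le C_K\,\rho\,G_\rho(g).
\end{equation}

Add \eqref{E:narrow} and \eqref{E:broad}, and take $K$ so large that the term in $\|h\|_q$ is absorbed. Replacing $h$ by $g$ with the help of \eqref{E:h} and (G1), we obtain
$$
\|g\|_q\le C\eta\,\cG_{\delta_1}(g)+C_K\rho^{\min(c,1)}G_\rho(g).
$$
For small $\rho$, and then small $\delta$, the right side is at most $(C+1)\eta\,\cG_\delta(g)$. Hence $V$ is good. \qed

\section{Proof of Proposition \ref{P:gauge}}\label{S:incidence}

Let $\varphi_\tau$ be a smooth partition of unity adapted to the $\sigma$-cubes $\tau$ in a fixed large ball, and write $g_\tau=\varphi_\tau(D)g$. Set $\mu_\tau:=\mu(10\tau)+\sigma^n$, so that $\sum_\tau\mu_\tau\lesssim1$, and define
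$$
\mathcal C_\sigma(g)^q:=\sigma^{-\eps q}\sum_\tau\mu_\tau^{1-q/2}\|g_\tau\|_q^q .
$$
Let $f$ be as in (G2). Each $\varphi_\tau$ is supported in a slab of width $O(\sigma)$. So \eqref{E:hyp} shows that for any multipliers $0\le\chi_\vartheta\le1$ with boundedly overlapping supports,
\begin{equation}\label{E:caps}
\sum_\vartheta\mathcal C_\sigma(\chi_\vartheta(D)f)^q\lesssim A^q\sum_\tau\mu_\tau\lesssim A^q,\qquad\sigma\ge\delta.
\end{equation}
Since $\dim V_u<m$, the inductive hypothesis in Theorem \ref{T:slab} and \eqref{E:hyp} also give
\begin{equation}\label{E:lower}
S\big(N\cap(V_u)_{Cs}\big)\lesssim As^{\eps/2},\qquad\delta\le s\le1 .
\end{equation}
Property (G1) will be evident in each construction.

For part (1), take $G_\rho^q:=\sum_i\mathcal C_{\sigma_i}^q$, and use \eqref{E:caps} and H\"older's inequality.

For part (2), extend $F$ smoothly to a neighborhood of $M_0$ in $\R^n$. Pull back a partition of unity at scale $\rho$ by $F$, cut it off to this neighborhood, and multiply it by $\rho^{-\eps/2}$. Property (G2) follows from \eqref{E:lower}, and only $O(1)$ of the multipliers meet the spectrum of $g$.

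The rest of the section proves part (3).

\subsection{An incidence estimate}
Fix a chart $\cK\subset\Gamma$ and a small scale $\sigma$, and put $a:=\sigma^{\eps/6}$. For $(b,u)$, $(b_1,u)$ and $(b',u')$ in $\cK$, we have
\begin{equation}\label{E:chart}
\dist(b_1-b,T_bV_u^\Gamma)\lesssim|b_1-b|^2,\qquad\dist(b,V_{u'})\lesssim|u-u'| .
\end{equation}
A cube $\tau$ is \emph{incident} to $u$ if it lies within $C\sigma$ of a point of $V_u^\cK$. We fix such a point $b(\tau,u)$. Two directions $u,u'$ incident to $\tau$ are \emph{transversal at $\tau$} if
$$
\dist\big(u',T_{b(\tau,u)}V_u^\Gamma\big)\ge a\qquad\text{and}\qquad\dist\big(u,T_{b(\tau,u')}V_{u'}^\Gamma\big)\ge a .
$$
A \emph{$u$-row} is the set of cubes whose centers project into one cube of the $\sigma$-grid in $u^\perp$.

\begin{lemma}\label{L:trans}
\leavevmode
\begin{itemize}
\item[(1)] If $\tau$ is incident to $u$, then the directions incident to $\tau$ and not transversal to $u$ at $\tau$ are covered by $O(1)$ balls of radius $\sigma^{c_1}$, for some $c_1\in(0,1)$ depending on $\cK$ and $\eps$.
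\item[(2)] A $u'$-row contains $O(a^{-3})$ cubes at which $u$ and $u'$ are transversal.
\end{itemize}
\end{lemma}

\begin{proof}
For $(b,u)\in\cK$, consider the set of $u'$ for which some $(b',u')\in\cK$ satisfies $|b'-b|\le a$ and
$$
\min\{\dist(u',T_bV_u^\Gamma),\ \dist(u,T_{b'}V_{u'}^\Gamma)\}\le a .
$$
This set has bounded complexity, hence $O(1)$ connected components. The supremum of their diameters over all $(b,u)$ is a semialgebraic function of $a$. It tends to $0$ with $a$, since otherwise a limit of components would be an infinite set contradicting (B). Now (1) follows from (S2).

For (2), take two such cubes whose points $b(\cdot,u)$ are at distance $t\le a^2$. These points differ by $\pm tu'+O(\sigma)$. So \eqref{E:chart} gives $ta\lesssim t^2+\sigma$, that is, $t\lesssim\sigma/a$. The row splits into $O(a^{-2})$ pieces, each containing $O(a^{-1})$ such cubes.
\end{proof}

Let $X$ be a set of cubes. A \emph{block} with direction $u$ is a nonempty set $E\subset X$ of cubes incident to $u$ such that, for some dyadic $r\ge1$,
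\begin{itemize}
\item every $u$-row that meets $E$ contains at least $r$ and fewer than $2r$ of its cubes, and
\item $r\,\#E\ge a^{-5}\,\#X$.
\end{itemize}
Blocks are the configurations on which decoupling loses a power. The next lemma says that, apart from a small set, the blocks through a cube can be confined to boundedly many directions.

\begin{lemma}\label{L:inc}
There are a set $Y\subset X$ with $\#Y\lesssim a\,\#X$ and, for each $\tau\in X$, a set $\cU(\tau)$ of directions incident to $\tau$, covered by $O(1)$ balls of radius $\sigma^{c_1}$, with the following property. For every $u$, the set
$$
\{\tau\in X\setminus Y:\ \tau\text{ is incident to }u,\ u\notin\cU(\tau)\}
$$
is a union of two sets, neither of which contains a block with direction $u$.
\end{lemma}

\begin{proof}
Choose a maximal family $\mathcal B_1$ of disjoint blocks, with union $X_1$. For $\tau\in X_1$, let $u_1(\tau)$ be the direction of its block. Let $\cU(\tau)$ consist of the incident directions that are not transversal to $u_1(\tau)$ at $\tau$. For $\tau\notin X_1$, put $\cU(\tau)=\emptyset$.

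Next choose a maximal family $\mathcal B_2$ of disjoint blocks $E\subset X_1$ whose direction is transversal to $u_1(\tau)$ at every $\tau\in E$. Let $Y$ be their union. By maximality, neither the part of the displayed set outside $X_1$ nor the part inside $X_1$ contains a block with direction $u$.

To bound $\#Y$, sort the blocks in $\mathcal B_i$ by their parameter $r_i$ and by the dyadic size $y_i\sim\#E$. Each class has $O(\#X/y_i)$ blocks, and these have $O(\#X/r_i)$ rows in total. Fix a class in each family, and let $Y'$ be the set of cubes covered by both. Apply Lemma \ref{L:trans}(2) to a block from one class and a row from the other. Doing this in both orders gives
$$
\#Y'\lesssim a^{-3}\min\Big\{\frac{(\#X)^2}{y_1r_2},\frac{(\#X)^2}{y_2r_1}\Big\}\le a^{-3}\frac{(\#X)^2}{(r_1y_1r_2y_2)^{1/2}}\lesssim a^2\,\#X .
$$
There are $O(\log^4(1/\sigma))$ pairs of classes.
\end{proof}

\subsection{Construction of the gauge}
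At each scale $\sigma_i$, sort the cubes into $O(\log(1/\sigma_i))$ sets $X$ according to the dyadic size of $\mu_\tau$, and apply Lemma \ref{L:inc} to each. The union $Y_i$ of the exceptional sets satisfies
\begin{equation}\label{E:Y}
\sum_{\tau\in Y_i}\mu_\tau\lesssim\sigma_i^{\eps/6}.
\end{equation}
Let $\vartheta$ range over a maximal $\rho^{c_1}$-separated subset of the directions that occur in $\cK$. Let $X_{i,\vartheta}$ be the set of $\sigma_i$-cubes $\tau$ for which $\cU(\tau)$ comes within $\rho^{c_1}$ of $\vartheta$. Each cube belongs to $O(1)$ of these sets.

For a set $E$ of cubes, let $0\le\omega_E\le1$ be smooth at their scale, equal to $1$ on $\operatorname{supp}\varphi_\tau$ for all $\tau\in E$, and supported in $\bigcup_{\tau\in E}10\tau$. Define
$$
\chi_*:=1-\prod_i(1-\omega_{Y_i}),\qquad\chi_\vartheta:=(1-\chi_*)\Big(1-\prod_i(1-\omega_{X_{i,\vartheta}})\Big).
$$
The supports of the $\chi_\vartheta$ have bounded overlap. By \eqref{E:chart}, that of $\chi_\vartheta$ lies within $C\rho^{c_1}$ of $V_\vartheta$. With $c:=c_1\eps/12$, and with $\chi$ ranging over $\chi_*$ and the $\chi_\vartheta$, put
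$$
G_\rho(g)^q:=\rho^{-cq}\sum_\chi\|\chi(D)g\|_q^q+\sum_i\Big(\mathcal C_{\sigma_i}(g)^q+\sum_\chi\mathcal C_{\sigma_i}(\chi(D)g)^q\Big).
$$
By \eqref{E:Y} and $S(N)\le A$, we have $\|\chi_*(D)f\|_q\lesssim A\rho^{\eps/12}$. The remaining terms of $G_\rho(f)$ are bounded by \eqref{E:lower} and \eqref{E:caps}. Thus (G2) holds.

Given $u$ and $g$, choose $\vartheta$ within $\rho^{c_1}$ of $u$, and set $h:=(1-\chi_*-\chi_\vartheta)(D)g$. Then
$$
\|g-h\|_q\lesssim\rho^cG_\rho(g),\qquad\mathcal C_{\sigma_i}(h)\lesssim G_\rho(g).
$$
Fix $\sigma=\sigma_i$. If $h_\tau\ne0$, then $\tau$ is incident to $u$, $\tau\notin Y_i$, and $u\notin\cU(\tau)$. By Lemma \ref{L:inc}, these cubes split into $O(\log^2(1/\sigma))$ sets $E$ of the following kind: $E$ lies in one class $X$, it has about $r$ cubes in each $u$-row that it meets, and
$$
r\,\#E\le a^{-5}\#X\lesssim a^{-5}\mu_\tau^{-1},\qquad\tau\in E .
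$$
Interpolation between $L^2$ and $L^\infty$, as in \cite[Lemma 6.1]{TVV}, bounds the $L^q$ norm of a sum of $r$ functions $h_\tau$ by $Cr^{2\alpha}(\sum\|h_\tau\|_q^q)^{1/q}$. With H\"older's inequality over the $O(\#E/r)$ rows,
$$
\Big(\sum_{\text{rows}}\Big\|\sum_{\tau\in E\cap\text{row}}h_\tau\Big\|_q^2\Big)^{1/2}\lesssim(r\,\#E)^\alpha\Big(\sum_{\tau\in E}\|h_\tau\|_q^q\Big)^{1/q}\lesssim a^{-5\alpha}\sigma^\eps\,\mathcal C_\sigma(h).
$$
Each piece $h_P$ in the definition of $D_\sigma^{\R u}(h)$ is obtained from $O(1)$ row sums by convolution with a measure of bounded mass. Summing over $E$ and using $\alpha<\frac12$, we get
$$
D_\sigma^{\R u}(h)\lesssim a^{-3}\sigma^\eps G_\rho(g)=\sigma^{\eps/2}G_\rho(g).
$$
This completes the proof of Proposition \ref{P:gauge}. \qed

\section{Bounds on sheets}\label{S:sheets}

Theorem \ref{T:slab} does not cover hypersurfaces in $\R^5$ or $\R^6$. For these we use the regularity of the set $N$ itself. The result of this section holds in every dimension. Put $d:=n-1$, and let $k_0$ be a large integer depending only on $n$.

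\begin{proposition}\label{P:sheet}
Let $2<q\le q_n$, let $T$ be large, let $0<h\le2$, and let $Q\subset\R^d$ be a cube of side $1/T$. Suppose that on $3Q$ we have $|\partial^\beta\phi|\lesssim T^{|\beta|}$ for $|\beta|\le k_0$, and that each singular value of $D^2\phi$ varies there by at most a factor $2$. Put
\begin{align*}
N&:=\{(y,w):\ y\in Q,\ 0<w-\phi(y)<2h\},\\
N^*&:=\{(y,w):\ y\in3Q,\ 0<w-\phi(y)<h\}.
\end{align*}
For each small $\eta>0$ there is $K\in[T^{1/\eta},T^{C_\eta}]$ such that
$$
S(N)\lesssim K^Cv(N^*)^\alpha+K^{C\eta}\log(2+1/h)\sup_HS(N^*\cap H_{1/K}),
$$
where the exponent $C$ depends only on $n$.
\end{proposition}

\begin{proof}
Write $s$ for the supremum on the right. A cap of radius $ch^{1/2}/T$ shows that $v(N^*)\gtrsim T^{-d}h^{(n+1)/2}$. Since $\alpha\le\frac1{n+1}$,
\begin{equation}\label{E:hv}
h\lesssim T^Cv(N^*)^{2\alpha}.
\end{equation}

\emph{Step 1: Planks.} Let $K_0=T^{1/\eta}$ and $K_{i+1}=K_i^{4/\eta}$. For some $K=K_i$ with $i\le d$, no singular value at the center of $Q$ lies in $(K^{-4},K^{-\eta})$. Let $r$ be the number of singular values that are at least $K^{-\eta}$.

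If $r=0$, then $N^*$ lies in a slab of width $O(K^{-4}+h)$. Hence $S(N)\lesssim s$ when $h\le1/K$. When $h>1/K$, we use $S(N)\lesssim1$ and \eqref{E:hv}.

Assume $r\ge1$. At the cost of a factor $K^{C\eta}$, we may localize $y$ to a ball of radius $K^{-10\eta}$. After a rotation, $y=(y',y'')\in\R^r\times\R^{d-r}$, and the matrix $\partial_{y'}^2\phi$ has inverse $O(K^\eta)$ on the concentric ball of radius $K^{-5\eta}$. Solve $\partial_{y'}\phi=\zeta$ as $y'=Y(\zeta,y'')$, on a ball of radius $K^{-7\eta}$, and set
$$
\phi^*(\zeta,y''):=\phi(Y,y'')-\zeta\cdot Y .
$$
Then $\partial_\zeta\phi^*=-Y$. The matrix $\partial^2_{y''}\phi^*$ is the Schur complement of $\partial_{y'}^2\phi$ in $D^2\phi$, so it is $O(K^{-4+C\eta})$. The fourth derivatives of $\phi^*$ are $O(K^{C\eta})$. Interpolating derivatives in $\zeta$ gives $\partial_{y''}^2Y=O(K^{-2+C\eta})$. Thus each level set of $\partial_{y'}\phi$ lies within $1/K$ of an affine subspace of codimension $r$.

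The set $N$ is covered by $O(1)$ vertical translates of $\{h/4\le w-\phi\le h/2\}$. By $TT^*$, it suffices to bound the $L^{q'}\to L^q$ norm of $\mathfrak m(D)$, where
$$
\mathfrak m(y,w):=\chi(y)\,\psi\big((w-\phi(y))/h\big)
$$
is a nonnegative bump supported in $N^*$ over the localized ball. Decompose $\mathfrak m=\sum_{j\in\Z^r}\mathfrak m_j$ smoothly, so that $|\partial_{y'}\phi-j/K|\lesssim1/K$ on the support of $\mathfrak m_j$.

By the preceding discussion, $\mathfrak m_j$ is supported in $P_j\times\R$, where $P_j$ is a parallelepiped of thickness $K^{-1+C\eta}$ in the $y'$ directions. On $2P_j$ we have $|\partial_{y'}\phi-j/K|\lesssim K^{-1+C\eta}$, so the sets $2P_j$ have overlap $O(K^{C\eta})$. Let $\Pi_j$ be a smooth frequency projection adapted to $2P_j\times\R$, with symbol $1$ on $P_j\times\R$. By Cauchy--Schwarz and duality,
\begin{equation}\label{E:plank}
|\langle\mathfrak m_j(D)f,g\rangle|\lesssim K^{C\eta}s^2\|\Pi_jf\|_{q'}\|\Pi_jg\|_{q'} .
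\end{equation}
Interpolation between $L^1$ and $L^2$ gives
\begin{equation}\label{E:HY}
\sum_j\|\Pi_jf\|_{q'}^q\lesssim K^{C\eta}\|f\|_{q'}^q .
\end{equation}

\emph{Step 2: The kernel.} Up to a constant, the kernel of $\mathfrak m_j(D)$ is
$$
k_j(z,t)=h\check\psi(ht)\int e^{i(z\cdot y+t\phi(y))}\chi_j(y)\,dy,\qquad|\partial^\beta\chi_j|\lesssim K^{2|\beta|}.
$$
Let $|(z,t)|\sim L\ge K^{10}$. Then $|k_j(z,t)|\lesssim hL^{-10n}$ in each of the cases
$$
|z'+tj/K|\ge CL/K,\qquad|t|\lesssim L/T^2,\qquad L\ge h^{-2}.
$$
In the first two, each integration by parts gains $L^{-1/2}$. In the third we may assume $h|t|\ge L^{1/4}$, and we use the decay of $\check\psi$. By Young's inequality, these parts of the kernel and the part with $L\lesssim K^{10}$ contribute $O(K^Ch)$ to the operator norm, also after restriction to any subset of $\R^n\times\R^n$. This is acceptable by \eqref{E:hv}.

Make a Whitney decomposition of the rest of $\R^n\times\R^n$ into products $X_0\times Y_0$ of cubes of side about $L/T^3$ at distance about $L$. Only $O(\log(2+1/h))$ dyadic values of $L$ remain, and each cube occurs in $O(T^C)$ products. We may assume that the $t$ coordinates of $X_0$ and $Y_0$ are separated by $L/T^2$. Since $q'\le2$, it suffices to bound the main term by $K^{C\eta}s^2$ when $f$ and $g$ are supported in $Y_0$ and $X_0$ and have $L^{q'}$ norm $1$.

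\emph{Step 3: Two tiles determine a plank.} Cut $X_0$ and $Y_0$ into tiles $X$ and $Y$ of side about $L/K$. For each $j$, group the tiles according to the value of $z'+tj/K$ at their centers, rounded at scale $TL/K$. By Step 2, only pairs of groups with nearby values contribute. Index these by $\nu=(j,\mathcal X_\nu,\mathcal Y_\nu)$. A given tile and a given $j$ occur together in $O(1)$ indices. By the separation in $t$, a given pair $(X,Y)$ occurs in $O(T^C)$ indices.

Apply \eqref{E:plank} for each $\nu$. Truncating the kernel of $\Pi_j$ at distance $L/K$ introduces errors $O(K^{-10n})$, which are harmless. So it remains to bound
\begin{equation}\label{E:sum}
\sum_\nu\Big(\sum_{Y\in\mathcal Y_\nu}\|\Pi_jf_Y\|_{q'}^{q'}\Big)^{1/q'}\Big(\sum_{X\in\mathcal X_\nu}\|\Pi_jg_X\|_{q'}^{q'}\Big)^{1/q'}
\end{equation}
by $K^{C\eta}$, where $f_Y=1_Yf$ and $g_X=1_Xg$. Put
$$
a_\nu:=\sum_{Y\in\mathcal Y_\nu}\|f_Y\|_{q'}^{q'},\qquad b_\nu:=\sum_{Y\in\mathcal Y_\nu}\|\Pi_jf_Y\|_{q'}^q\|f_Y\|_{q'}^{q'-q},
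$$
omitting tiles with $f_Y=0$, and define $\tilde a_\nu,\tilde b_\nu$ likewise from $g$. By H\"older's inequality, the first factor in \eqref{E:sum} is at most $b_\nu^{1/q}a_\nu^{1-2/q}$. Hence \eqref{E:sum} is at most
$$
\Big(\sum_\nu b_\nu\Big)^{1/q}\Big(\sum_\nu\tilde b_\nu\Big)^{1/q}\Big(\sum_\nu a_\nu\tilde a_\nu\Big)^{1-2/q}.
$$
The first two sums are $O(K^{C\eta})$ by \eqref{E:HY}. The third is $O(T^C)$ by the bound on pairs of tiles.
\end{proof}

\section{Proof of Theorem \ref{T:knapp}}\label{S:knapp}

We split a semialgebraic set into sheets and a part lying near a variety of codimension two. The first lemma is a standard estimate of Yomdin--Gromov type \cite{Yo}.

\begin{lemma}\label{L:reg}
Let $g:\R^d\to\R$ be semialgebraic of bounded complexity, and let $r>0$. There is a semialgebraic set $Z$, of bounded complexity and dimension less than $d$, such that off $Z_r$ the function $g$ is $C^{k_0}$ and $|\partial^\beta g|\le Cr^{-|\beta|}|g|$ for $|\beta|\le k_0$.
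\end{lemma}

\begin{proof}
The set where the conclusion fails has bounded complexity. If it contains no ball of radius $r/2$, we may take $Z$ to be its boundary. By scaling, it suffices to find one point of the unit ball where $|\partial^\beta g|\lesssim|g|$.

On some ball of radius $\gtrsim1$, the function $g$ is continuous and satisfies $P(y,g(y))=0$, with $P$ squarefree of bounded degree. By equivalence of norms on polynomials, this ball contains the center of a complex ball of radius $\gtrsim1$ on which the discriminant and the nonzero coefficients of $P(y,\cdot)$ are comparable in modulus to positive constants. There $g$ extends holomorphically. At a nonzero root, two terms of $P$ have comparable size. So the moduli of the nonzero roots lie in $O(1)$ dyadic intervals. By connectedness, $g$ vanishes identically or $|g|$ is comparable to a constant. Cauchy's estimates finish the proof.
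\end{proof}

\begin{lemma}\label{L:step}
Let $N$ be as in Theorem \ref{T:knapp}, and let $\eps>0$. There are $c,C>0$, depending only on $n$, $q$, $D$ and $\eps$, such that for $T\ge C$ and $0<\delta<\frac12$,
$$
S(N)\lesssim T^C\big(v(N)^\alpha+\delta\big)+\log(1/\delta)\,\rho^{-\eps}S(N\cap H_\rho)
$$
for some hyperplane $H$ and some $\rho\in[T^{-C},T^{-c}]$.
\end{lemma}

\begin{proof}
Let $\pi_i$ be the projection that omits the $i$th coordinate $w$. Up to a null set, $N$ is a union of $O(1)$ cells $\{y\in\Omega,\ \phi(y)<w<\tilde\phi(y)\}$, with $\Omega$ open and $\phi,\tilde\phi$ Nash. Apply Lemma \ref{L:reg}, with $r$ a large multiple of $1/T$, to $\phi$, to $\tilde\phi-\phi$, and to the singular values of $D^2\phi$, all extended by zero. We obtain a compact set $Z^i\subset\R^d$, of bounded complexity and dimension at most $n-2$, with the following property. If $Q$ is a cube of side $1/T$ at distance at least $C/T$ from $Z^i$, then all these functions vary by at most a factor $2$ on $3Q$.

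If such a cube meets $\Omega$, then $h\le\tilde\phi-\phi\le2h$ on $3Q$ for some $h>0$. When $h\le\delta^{1/\alpha}$, the part of the cell over $Q$ contributes $O(\delta)$. Otherwise we apply Proposition \ref{P:sheet}, noting that $N^*\subset N$. There are $O(T^d)$ cubes, and $T\le K^\eta$. Taking $\eta$ to be a small multiple of $\eps$, the total contribution has the required form.

What remains of $N$ lies in
$$
E:=[-1,1]^n\cap\bigcap_{i=1}^n\pi_i^{-1}(Z^i_a),\qquad a:=C/T.
$$
We claim that $E\subset M_{Ca^c}$ for some semialgebraic $M$ of bounded complexity and dimension at most $n-2$. Theorem \ref{T:slab} then completes the proof, because $(n-2,n)$ is admissible for $n\le6$.

To prove the claim, take any sequence of data $(Z^1,\dots,Z^n,a)$ with $a\to0$. Along a subsequence, $Z^i\to\hat Z^i$, and $E$ lies within $o(1)$ of $[-1,1]^n\cap\bigcap_i\pi_i^{-1}(\hat Z^i)$. By (S1), this set has complexity at most some fixed $D'$. It contains no piece of a hypersurface, since some $\pi_i$ would map such a piece onto a set with interior. Now consider the infimum of those $s$ for which every such $E$ lies in $M_s$, for some $M$ of complexity at most $D'$ and dimension at most $n-2$. It is a semialgebraic function of $a$, and we have shown that it tends to $0$. The claim follows from (S2).
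\end{proof}

\begin{proof}[Proof of Theorem \ref{T:knapp}]
We may assume that $\delta$ is small. Take $T=\delta^{-\eps/C}$, with $C$ from Lemma \ref{L:step} for complexity $D+2n$. Start from $P_0=[-1,1]^n$. Given a parallelepiped $P_i$, rescale it to $[-1,1]^n$ and apply the lemma to the image of $N\cap P_i$. Since $S$ and $v^\alpha$ scale in the same way, we obtain a parallelepiped $P_{i+1}$ with $|P_{i+1}|\sim\rho_i|P_i|$ and
$$
S(N\cap P_i)\lesssim\delta^{-\eps}\big(v(N)^\alpha+\delta\big)+\log(1/\delta)\,\rho_i^{-\eps}S(N\cap P_{i+1}).
$$
Stop as soon as $|P_i|\le\delta^{1/\alpha}$, at which point $S(N\cap P_i)\lesssim\delta$. This takes $O_\eps(1)$ steps, and $\prod_i\rho_i\gtrsim\delta^{1/\alpha+\eps}$. Therefore $S(N)\lesssim\delta^{-C_q\eps}(v(N)^\alpha+\delta)$. Replace $\delta$ by $\delta^2$ and decrease $\eps$.
\end{proof}

\section{Summing over the curvature}\label{S:sum}

We now prove Theorem \ref{T:main}. We may assume that $\Sigma$ is the graph of a smooth function $\phi$ over a small ball in $\R^d$. Let $\chi$ be a cutoff for that ball. For dyadic $\lambda\ge1$, let $a_\lambda\ge0$ be $\chi$ times a smooth cutoff to the region $|\det D^2\phi|\sim1/\lambda$, chosen so that $|\partial^\beta a_\lambda|\lesssim\lambda^{|\beta|}$ and $|\kappa|^\gamma\lesssim\sum_\lambda\lambda^{-\gamma}a_\lambda$.

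\begin{lemma}\label{L:dyadic}
For every $\eps>0$,
$$
\int|\hat g(y,\phi(y))|^2a_\lambda(y)\,dy\lesssim\lambda^{\frac1{n+1}+\eps}\|g\|_{p_n}^2 .
$$
\end{lemma}

Summing over $\lambda$ gives $\mathcal R(p_n,\gamma)$ for $\gamma>\frac1{n+1}$. For $p<p_n$, interpolation with the trivial $L^1$ bound replaces the exponent of $\lambda$ by one smaller than $\frac1{n+1}$, and summing gives $\mathcal R(p,\frac1{n+1})$. So only the lemma remains.

\begin{proof}[Proof of Lemma \ref{L:dyadic}]
Let $q=q_n$, so that $\alpha=\frac1{n+1}$. We must bound the $L^{q'}\to L^q$ norm of convolution with
$$
k(z,t):=\int e^{i(z\cdot y+t\phi(y))}a_\lambda(y)\,dy .
$$
We may assume that $\lambda$ is large. Put $L:=\lambda^B$, with $B$ large in terms of $n$. Cover the support of $\chi$ by $O(\lambda^{d\eps})$ cubes $Q$ of side $\lambda^{-\eps}$. On $2Q$, approximate $\phi$ to within $O(1/L)$ in $C^2$ by a Taylor polynomial $\phi_Q$ of degree $O_\eps(1)$. Fix $\psi$ with $\psi(0)=1$ and $\hat\psi\in C_c^\infty(\R)$, and split $k=\psi(t/L)k+(1-\psi(t/L))k$.

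The multiplier of the first term is $O(L)$. It is supported in the union of the semialgebraic sets
$$
N_Q:=\{(y,w):\ y\in Q,\ |w-\phi_Q(y)|\le C/L,\ |\det D^2\phi_Q(y)|\ge c/\lambda\}.
$$
Consider an ellipsoid in $N_Q$, with projection $E\subset\R^d$. The midpoints of its vertical chords form the graph of an affine function, which is within $O(1/L)$ of $\phi_Q$ on $E$. Markov's inequality then gives $|\det D^2\phi_Q|\lesssim L^{-d}|E|^{-2}$ at the center of $E$. By John's theorem, $v(N_Q)\lesssim\lambda^{1/2}L^{-(n+1)/2}$. Theorem \ref{T:knapp} with $\delta=1/L$ shows that the first term has norm
$$
\lesssim L\sum_QS(N_Q)^2\lesssim\lambda^{\frac1{n+1}+C\eps}.
$$

For the second term, let $|t|\ge L^{1/2}$. The critical points of the phase in the region $|\det D^2\phi|\gtrsim1/\lambda$ are $\gtrsim\lambda^{-2}$ apart. Each lies within $O(\lambda/L)$ of a nondegenerate solution of $\nabla\phi_Q=-z/t$. By B\'ezout's theorem, there are $O(\lambda^{d\eps})$ of them. Stationary phase on balls of radius $c\lambda^{-2}$ gives
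$$
|k(z,t)|\lesssim\lambda^{\frac12+d\eps}|t|^{-d/2}+\lambda^{C}|t|^{-d/2-1},
$$
and the last term is negligible when $B$ is large. Interpolating with Plancherel's theorem, we see that convolution on $\R^d$ with $(1-\psi(t/L))k(\cdot,t)$ has $L^{q'}\to L^q$ norm
$$
\lesssim\lambda^{\frac1{n+1}+C\eps}|t|^{-2/q}.
$$
The same bound holds for $|t|\le L^{1/2}$, since then $|1-\psi(t/L)|\lesssim|t|/L\le|t|^{-2/q}$. The Hardy--Littlewood--Sobolev inequality in $t$ completes the proof.
\end{proof}

\end{document}
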